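\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\def\R{{\mathbb R}}
\def\e{{\epsilon}}
\def\B{{\mathcal B}}
\def\mR{{\mathscr R}}
\def\mS{{\mathscr S}}
\def\mT{{\mathscr T}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Space-time resonances of arbitrary size]{Space-time resonances of arbitrary size\\ for quadratic dispersive systems in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering of small solutions to quadratic first order systems on $\R\times\R^3$ whose dispersion relations have non-degenerate Hessians. No symmetry is assumed. For semilinear systems the space-time resonant set may be as large as possible: for algebraic symbols, the nonlinearity only has to vanish at output frequencies that resonate with \emph{every} input frequency. Quasilinear systems are covered when the time and space resonant sets meet transversally, which is the generic case. The results apply to Klein--Gordon systems with arbitrary light cones.
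\end{abstract}

\maketitle

\section{Introduction}

The long time behavior of small solutions to a quadratic dispersive equation is usually decided by studying its resonances. Pusateri and Shatah \cite{PS} sought resonance conditions valid for a whole class of first order systems. For the dispersion relation $|\xi|$ in $\R^3$ they obtained one: the symbol of the nonlinearity should be a combination of the phase and its gradient, so that it vanishes on the space-time resonant set. They also pointed out a gap in the general theory \cite[Section 3]{PS}. The space-time resonance method gives no criterion for how large the resonant set may be, and each equation needs its own treatment.

We give such criteria for finite systems on $\R\times\R^3$ of the form
\begin{equation}\label{sys}
\partial_t u_a=i\Lambda_a(D)u_a+\sum_{b,c}T_{q_{abc}}(u_b,u_c),\qquad u(0)=u^0,
\end{equation}
where $D=-i\nabla$ and
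\[
\widehat{T_q(f,g)}(\xi)=\int q(\xi,\eta)\hat f(\eta)\hat g(\xi-\eta)\,d\eta .
\]
If complex conjugates occur, we list them among the unknowns. Throughout, the $\Lambda_a$ are real, all symbols are smooth, and for some $m$ and all $\alpha$,
\begin{equation}\label{D}
|\partial^\alpha\Lambda_a|\lesssim_\alpha\jp{\xi}^m,\qquad
|\det\nabla^2\Lambda_a|\gtrsim\jp{\xi}^{-m},\qquad
|\partial^\alpha q_{abc}|\lesssim_\alpha\jp{(\xi,\eta)}^m .
\end{equation}

High frequencies are controlled by one of two standard properties. We call \eqref{sys} \emph{semilinear} if, for all integers $N\ge0$ and all $a,b,c$,
\begin{equation}\label{S}
\|e^{it\Lambda_a}T_{q_{abc}}(f,g)\|_{W^{N,3}}\lesssim_N|t|^{-1/2}
\big(\|f\|_{W^{N,3}}\|g\|_{L^3}+\|f\|_{L^3}\|g\|_{W^{N,3}}\big).
\end{equation}
We say that it \emph{has energy estimates} if Schwartz data (obeying the reality conditions, if there are any) give a unique Schwartz solution which exists as long as $\|u\|_{W^{m,\infty}}$ stays below a fixed constant, and which then satisfies, for all large $N$,
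\begin{equation}\label{E}
\|u(t)\|_{H^N}\le C_N\|u^0\|_{H^N}\exp\Big(C_N\int_0^t\|u(s)\|_{W^{m,\infty}}\,ds\Big).
\end{equation}
The second property allows quasilinear terms. Our main results are the following.

\begin{theo}\label{th1}
Let \eqref{sys} be semilinear and of finite type in the sense of Definition \ref{def1}. For every large $N_0$ there are $N$ and $\e_0>0$ such that, if
\[
\|u^0\|_{W^{N,1}}\le\e\le\e_0,
\]
then there is a unique solution $u\in C([0,\infty);H^{N_0})$. It satisfies
\[
\|u\|_{L^4([T,2T];L^3)}\lesssim\e T^{-1/4}\qquad(T\ge1),
\]
and $e^{-it\Lambda}u(t)$ converges in $H^{N_0}$ as $t\to\infty$.
\end{theo}

\begin{theo}\label{th2}
Let \eqref{sys} have energy estimates and be transversal in the sense of Definition \ref{def2}. There are $N$ and $\e_0,\gamma>0$ such that Schwartz data with
\[
\|u^0\|_{H^N}+\|\jp{x}^Nu^0\|_{L^2}\le\e\le\e_0
\]
give a global solution. It satisfies
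\[
\sup_{t\ge0}\|u(t)\|_{H^N}+\int_0^\infty\|u(t)\|_{W^{m,\infty}}\,dt\lesssim\e,
\]
and $e^{-it\Lambda}u(t)$ converges in $L^2$ at the rate $t^{-1/2-\gamma}$.
\end{theo}

The finite type condition does not restrict the size of the space-time resonant set. Transversality allows a two-dimensional resonant set on which the nonlinearity does not vanish. Neither condition asks for resonant outputs to be separated from resonant inputs.

As an application, let $G_j$ be positive definite $3\times3$ matrices and $\mu_j>0$, and consider the real system
\begin{equation}\label{KG}
\partial_t^2\psi_j-\nabla\cdot G_j\nabla\psi_j+\mu_j^2\psi_j=F_j,\qquad j=1,\dots,d .
\end{equation}

\begin{cor}\label{cor}
Small, smooth and localized data give global solutions that scatter in each of the following cases.
\begin{enumerate}
\item System \eqref{KG} with any $G_j$, any masses, and any quadratic forms $F_j(\psi)$.
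\item System \eqref{KG} with any $G_j$, almost every choice of masses, and
\[
F_j=\sum_{k=1}^d\sum_{p,p'=1}^3h^{pp'}_{jk}\,\partial_p\partial_{p'}\psi_k+Q_j .
\]
Here $h^{pp'}_{jk}=h^{pp'}_{kj}=h^{p'p}_{jk}$ are any linear forms, and $Q_j$ any quadratic forms, in $(\psi,\partial_t\psi,\nabla\psi)$.
\item The system $i\partial_t\psi_j+\nabla\cdot A_j\nabla\psi_j=Q_j(\psi,\bar\psi)$, with any invertible real symmetric matrices $A_j$ and quadratic forms $Q_j$ that contain no term $\psi_k\bar\psi_l$ with $A_k=A_l$, and no term $\psi_k\psi_l$ or $\bar\psi_k\bar\psi_l$ with $A_k=-A_l$.
\end{enumerate}
\end{cor}

Three cases are not covered. The relation $|\xi|$ violates \eqref{D}, so our theorems complement the one in \cite{PS} and do not contain it. The exceptional masses in (2) are not treated. Finally, we make no claim about the terms excluded in (3), of which $|\psi|^2$ is the model.

\subsection{Background}
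Under \eqref{D} linear waves decay like $t^{-3/2}$. The $L^{p'}$--$L^p$ argument of Strauss \cite{St} then gives global solutions for nonlinearities of any degree greater than two, whatever their structure. At degree two it fails by a logarithm. Ginibre and Hayashi \cite{GH} obtained almost global solutions of quadratic Schr\"odinger equations in $\R^3$. Global solutions for $u^2$ and $\bar u^2$ are due to Hayashi and Naumkin \cite{HN}. Germain, Masmoudi and Shatah \cite{GMS} recovered them when they introduced the space-time resonance method; there the resonant set is a point. Wang \cite{W} treated $u\bar u$ with a symbol vanishing at zero output frequency.

For the Klein--Gordon equation, global existence was proved by Klainerman \cite{K} and Shatah \cite{Sh}. With several speeds there are genuine space-time resonances. Germain \cite{G} handled them under a separation condition. Ionescu and Pausader \cite{IP} replaced it with a non-degeneracy condition on the speeds and masses, and Deng \cite{De} treated general speeds and masses. These three papers are the closest to ours. All three concern radial dispersion relations, that is, scalar matrices $G_j$ in \eqref{KG}, and \cite{De} uses rotation vector fields. To our knowledge, no result of comparable generality was known without radial symmetry.

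We use several known ideas. Theorem \ref{th1} builds on Strauss's estimate. In Theorem \ref{th2}, the decomposition of the profile into spatial shells and the use of an auxiliary Fourier norm follow \cite{IP}. The transversal estimates go back to Bourgain \cite{B} and to Kenig, Ponce and Vega \cite{KPV}. The step functions of Section \ref{sec5} are the $U^2$ atoms of Koch and Tataru \cite{KT}.

\subsection{Notations}
We abbreviate \eqref{sys} as $\partial_tu=i\Lambda u+Q(u,u)$, and write $\|\cdot\|_p$ for $L^p$ norms. The group velocities and Hessians are $V_a=-\nabla\Lambda_a$ and $H_a=\nabla^2\Lambda_a$. Time is divided into the intervals
\[
I_l=[t_l,t_{l+1}],\qquad t_l=2^l-1,\quad l\ge0 .
\]
When working on $I_l$ we set $T=2^l$ and $K=T^\delta$, with $\delta>0$ small. We let $P$ be a smooth cutoff to frequencies $|\xi|\le2K$, equal to $1$ for $|\xi|\le K$. In an exponent, $C$ denotes a constant that depends \emph{only on the system}, and not on $\delta$. The constants implicit in $\lesssim$ may depend on all fixed parameters except $\e$.

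\section{Resonance analysis and the two conditions}

\subsection{Resonance analysis}
The profile $f=e^{-it\Lambda}u$ satisfies
\[
\partial_t\hat f_a(\xi)=\sum_{b,c}\int e^{it\phi}q_{abc}(\xi,\eta)\hat f_b(\eta)\hat f_c(\xi-\eta)\,d\eta,
\]
where
\[
\phi(\xi,\eta)=-\Lambda_a(\xi)+\Lambda_b(\eta)+\Lambda_c(\xi-\eta).
\]
For each interaction $(a,b,c)$, the time, space and space-time resonant sets are
\[
\mT=\{\phi=0\},\qquad\mS=\{\nabla_\eta\phi=0\},\qquad\mR=\mT\cap\mS .
\]
Unless stated otherwise, quantities with index $a$, $b$, $c$ are evaluated at $\xi$, $\eta$, $\xi-\eta$ respectively. Thus
\[
\nabla_\eta\phi=V_c-V_b,\qquad\nabla_\xi\phi=V_a-V_c,\qquad\nabla^2_\eta\phi=H_b+H_c .
\]
By \eqref{D}, $\mS$ is a three-dimensional manifold with local coordinate $p=\nabla\Lambda_b=\nabla\Lambda_c$. On it $d\xi=(H_b^{-1}+H_c^{-1})\,dp$. Hence the gradient of $\phi|_{\mS}$ in this coordinate is
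\[
\Theta:=(H_b^{-1}+H_c^{-1})\nabla_\xi\phi .
\]
We call $\{\xi\}\times\R^3$ a \emph{flat fiber} if $\phi(\xi,\cdot)\equiv0$.

\subsection{Finite type and transversal systems}

\begin{defin}\label{def1}
System \eqref{sys} is of \emph{finite type} if there are $k\ge1$ and $\kappa\in(0,1]$ such that every interaction satisfies
\begin{equation}\label{F}
|q(\xi,\eta)|\lesssim\jp{(\xi,\eta)}^C\Big(\sum_{|\alpha|\le k}|\partial_\eta^\alpha\phi(\xi,\eta)|\Big)^\kappa .
\end{equation}
\end{defin}

\begin{defin}\label{def2}
System \eqref{sys} is \emph{transversal} if every interaction with $q\not\equiv0$ satisfies
\begin{equation}\label{G}
|\phi|+|\nabla_\eta\phi|+|\Theta|\gtrsim\jp{(\xi,\eta)}^{-C}.
\end{equation}
\end{defin}

The non-resonant forms of \cite{PS} are combinations of $\phi$ and $\nabla_\eta\phi$, which corresponds to $k=1$ in \eqref{F}. We allow any $k$. Since $H_b^{-1}+H_c^{-1}=H_b^{-1}(\nabla_\eta^2\phi)H_c^{-1}$, a transversal system is of finite type with $k=2$.

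Both conditions become qualitative when the symbols are semi-algebraic. We use three facts from \cite[Sections 2.6, 8.1, 8.7]{BCR}, for functions on $\R^6$:
\begin{itemize}
\item continuous semi-algebraic functions grow at most polynomially;
\item if two such functions satisfy $\{F=0\}\subset\{g=0\}$, then $g^j=hF$ for some integer $j\ge1$ and a third such function $h$;
\item smooth semi-algebraic functions are analytic and form a Noetherian ring.
\end{itemize}
By the last fact, for large $k$ the sum in \eqref{F} vanishes exactly on the flat fibers. The first two facts then give, for semi-algebraic symbols:
\begin{itemize}
\item \eqref{F} holds if and only if $q$ vanishes on all flat fibers;
\item \eqref{G} holds if and only if $0$ is a regular value of $\phi|_{\mS}$.
\end{itemize}
By Sard's theorem, the latter is true after almost every shift of the dispersion relations by constants.

The finite type condition is used only through the following bound.

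\begin{lem}\label{sub}
Assume \eqref{F} and let $\sigma=\kappa/(8k)$. For $|\xi|\lesssim K$,
\[
\int_{|\eta|\lesssim K}|q|\min(T,|\phi|^{-1})\,d\eta\lesssim K^CT^{1-\sigma}.
\]
\end{lem}

\begin{proof}
We may assume that $T$ is large. Let $\lambda=T^{-1/(8k)}$. The region where the sum in \eqref{F} is at most $\lambda$ contributes $K^CT\lambda^\kappa$. The region $|\phi|\ge T^{-1/2}$ contributes $K^CT^{1/2}$.

Cover the rest by $O(K^3r^{-3})$ balls of radius $r$, a small multiple of $\lambda K^{-C}$. On each of them $|(e\cdot\nabla_\eta)^j\phi|\gtrsim\lambda$ for some unit vector $e$ and some $1\le j\le k$. By van der Corput's sublevel set lemma, a line parallel to $e$ meets $\{|\phi|\le T^{-1/2}\}$ inside the ball in a set of length $\lesssim(T^{-1/2}/\lambda)^{1/k}$. The remaining region therefore has measure at most $K^C\lambda^{-2}T^{-1/(2k)}=K^CT^{-1/(4k)}$.
\end{proof}

\subsection{Examples}
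We now deduce Corollary \ref{cor} from the two theorems.

\subsubsection*{Schr\"odinger systems}
Property \eqref{S} follows from the $L^{3/2}\to L^3$ decay estimate and the product rule. The matrix $\nabla_\eta^2\phi$ is constant, and it vanishes only for the excluded terms. So \eqref{F} holds with $k=2$, which proves (3). The mass resonant systems, for which $\mR$ is all of $\mS$, are included.

\subsubsection*{Semilinear Klein--Gordon systems}
Let $\omega_j(\xi)=(\mu_j^2+\xi\cdot G_j\xi)^{1/2}$ and $u_j^\pm=\psi_j\mp i\omega_j(D)^{-1}\partial_t\psi_j$. Then
\[
\partial_tu_j^\pm=\pm i\omega_j(D)u_j^\pm\mp i\omega_j(D)^{-1}F_j .
\]
This has the form \eqref{sys} and satisfies \eqref{D}. At frequency $\lambda\ge1$ the kernel of $e^{it\omega_j}$ is $O(\lambda^{5/2}|t|^{-3/2})$, so the $L^{3/2}\to L^3$ norm is $O(\lambda^{5/6}|t|^{-1/2})$. The factor $\omega_j^{-1}$ makes this summable over dyadic $\lambda$. Thus \eqref{S} holds in case (1).

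There are no flat fibers. Indeed, suppose that $\omega_k(\eta)\equiv\pm\omega_l(\xi-\eta)\pm\omega_j(\xi)$ for some fixed $\xi$. Squaring shows that $\omega_l$ is a polynomial, which is false. This proves (1).

\subsubsection*{Quasilinear Klein--Gordon systems}
In case (2) the symmetry of $h$ gives the usual energy estimate \eqref{E}. It remains to check that $0$ is a regular value of $\phi|_{\mS}$ for almost all masses.

Suppose that the indices $a,b,c$ belong to the fields $j,k,l$. For $z=(z_0,z')\in\R^{1+3}$ put $[z,\tilde z]=z_0\tilde z_0-z'\cdot G_j\tilde z'$. On $\mS$,
\[
(\Lambda_b,\eta)=\pm\mu_kz_k(p),\qquad(\Lambda_c,\xi-\eta)=\pm\mu_lz_l(p),
\]
where $z_i(p)=(1-p\cdot G_i^{-1}p)^{-1/2}(1,G_i^{-1}p)$ does not depend on the masses. Hence
\[
(\Lambda_a+\Lambda_b+\Lambda_c)\,\phi=[z,z]-\mu_j^2,\qquad z=\mu_kz_k\pm\mu_lz_l .
\]
The first factor does not vanish on $\mT$, so it suffices to show that $0$ is a regular value of the right side.

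If $j\notin\{k,l\}$, apply Sard's theorem to the parameter $\mu_j^2$. If $j=k\ne l$, use $[z_j,z_j]=1$ and $[z_j,z_l]>0$ to write the right side as
\[
\mu_l^2\,[z_j,z_l]\Big(\frac{[z_l,z_l]}{[z_j,z_l]}\pm\frac{2\mu_j}{\mu_l}\Big),
\]
and apply Sard's theorem to $\mu_j/\mu_l$. The case $j=l\neq k$ is symmetric. If $j=k=l$, the right side is $3\mu_j^2$ or $-\mu_j^2$ and never vanishes. This proves (2).

\section{Outline of the proof}

\subsection{The semilinear case}
Write $u=\sum_{j\ge-1}v_j$, where $v_{-1}$ is the linear solution and $v_j$ is the wave produced by the nonlinearity during $I_j$. In Strauss's norm each $v_j$ has size $O(\e^2)$, and the sum over $j$ gives the logarithm. To gain, we sort the inputs on $I_l$ by the time at which they were produced.

Two early waves have regular profiles, so Lemma \ref{sub} gains a power of $T$. An early wave and a late wave also gain a power, since the first decays well and the second is small in $L^2$. Two waves produced after time $T^{\theta}$, $\theta>0$, may gain nothing, but both are already small. For the sizes $e_j$ of the $v_j$ this gives
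\[
e_l\lesssim\e^2T^{-c_0}+\Big(\sum_{\theta l<j\le l}e_j\Big)^2,\qquad c_0>0 .
\]
This inequality propagates the summable bound $e_l\le\e(l+2)^{-3}$. The details are in Section \ref{sec4}.

\subsection{The quasilinear case}
A logarithmic gain cannot absorb a loss of derivatives, so here we need a power gain. We show that the profile changes by $O(T^{-1/2-\gamma})$ in $L^2$ during $I_l$. Any $\gamma>0$ makes $\|u\|_\infty$ integrable in time; this is proved in Section \ref{sec5}.

In Section \ref{sec6} we recover the bound on the profile. Resonant waves cannot all have the same velocity, and the resulting bilinear estimate suffices if one profile lies in $|x|\gg\sqrt T$. Otherwise we split both inputs into wave packets. Condition \eqref{G} makes their outputs almost orthogonal, and Lemma \ref{sub} prevents the inputs from concentrating on a few packets. The linear and bilinear tools are collected in the Appendix.

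\section{Estimates for semilinear systems}\label{sec4}

Define
\[
\|u\|_{l,N}=2^{l/4}\|u\|_{L^4(I_l;W^{N,3})},\qquad\|u\|_{*,N}=\sup_l\|u\|_{l,N},
\]
\[
\B_l(u,v)(t)=\int_{I_l\cap[0,t]}e^{i(t-s)\Lambda}Q(u,v)(s)\,ds .
\]
For $l'\ge l$ and $G\ge0$,
\begin{equation}\label{young}
2^{l'/4}\Big\|\int_{I_l}|t-s|^{-1/2}G(s)\,ds\Big\|_{L^4(I_{l'})}\lesssim T^{1/2}\|G\|_{L^2(I_l)} .
\end{equation}
For $l'\le l+1$ this is Young's inequality. For $l'\ge l+2$ use $t-s\ge2^{l'-1}$. Together with \eqref{S} it gives
\begin{equation}\label{tame}
\|\B_l(u,v)\|_{*,N}\lesssim\|u\|_{l,N}\|v\|_{l,0}+\|u\|_{l,0}\|v\|_{l,N}.
\end{equation}

\subsection{Interaction of two regular waves}

\begin{lem}\label{reg}
Let $l\ge1$, and let $h_1,h_2$ have frequencies at most $2K$. Then
\[
\|\B_l(e^{it\Lambda}h_1,e^{it\Lambda}h_2)\|_{*,0}\lesssim K^CT^{-\sigma/12}\|h_1\|_1\|h_2\|_1 .
\]
\end{lem}

\begin{proof}
Consider one interaction and normalize $\|h_i\|_1=1$. By \eqref{disp} and Lemma \ref{prod}, the quadratic term has norm $\lesssim K^CT^{-1/2}$ in $L^1(I_l;L^2)$. By \eqref{str} and Minkowski's inequality, the norm $\|\cdot\|_{l',0}$ of the output is $\lesssim K^C2^{l'/4}T^{-1/2}$. This suffices if $2^{l'}\le T^{2-\sigma/3}$.

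For larger $l'$ the output on $I_{l'}$ is a free wave $e^{it\Lambda_a}g$ with $\|g\|_2\lesssim K^CT^{-1/2}$. We estimate it in $L^\infty$. Write $h_2$ as a superposition of translates of the kernel of a smooth cutoff $\chi$ to frequencies $\lesssim K$. By translation invariance it suffices to consider
\[
\hat g(\xi)=\int\!\!\int_{I_l}e^{is\phi}q(\xi,\eta)\hat h_1(\eta)\chi(\xi-\eta)\,ds\,d\eta,\qquad|\hat h_1|\lesssim1 .
\]
Apply $\partial_\xi^\alpha$ with $|\alpha|\le4$. The term with the highest power of $s$ contains the factor $q$ and
\[
\Big|\int_{I_l}s^{|\alpha|}e^{is\phi}\,ds\Big|\lesssim T^{|\alpha|}\min(T,|\phi|^{-1}).
\]
The other terms are $O(K^CT^{|\alpha|})$. Lemma \ref{sub} therefore gives $|\partial^\alpha\hat g|\lesssim K^CT^{1-\sigma+|\alpha|}$.

Now use Lemma \ref{stat} with $R=\max(T,\sqrt t)$. Since $t\gtrsim T^{2-\sigma/3}$,
\[
\|e^{it\Lambda_a}g\|_\infty\lesssim K^Ct^{-3/2}T^{1-\sigma/2}.
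\]
Interpolation with the $L^2$ bound gives $\|e^{it\Lambda_a}g\|_3\lesssim K^Ct^{-1/2}T^{-\sigma/6}$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Let $\theta_2=\sigma/144$ and $\theta_1=\theta_2/48$. Choose $\delta$ small compared with $\theta_1$, and then $N\ge1/\delta$ large compared with $N_0$. Set $v_{-1}=e^{it\Lambda}u^0$. We take the data small in $W^{N+C,1}$. By \eqref{disp} we may then assume
\[
\|v_{-1}\|_{*,N}+\|u^0\|_{H^{N_0}}+\|u^0\|_1\le\e .
\]
We construct $v_j=\B_j(u,u)$ for $j\ge0$, with $u=\sum v_j$, and prove by induction that
\begin{equation}\label{ind}
\|v_j\|_{*,0}\le\e(j+2)^{-3},\qquad E_j:=\sum_{i\le j}\|v_i\|_{*,N}\le\e2^{(j+1)/16}.
\end{equation}
Suppose this is done for $j<l$.

\subsubsection*{Construction on $I_l$}
The sum $w=\sum_{j<l}v_j$ satisfies $\|w\|_{l,0}\le2\e$ and $\|w\|_{l,N}\le E_{l-1}$. By \eqref{tame}, the map $v\mapsto\B_l(w+v,w+v)$ is a contraction in the norm $\|\cdot\|_{l,0}$ on the complete set
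\[
\{v:\ \|v\|_{l,0}\le\e,\ \|v\|_{l,N}\le E_{l-1}\}.
\]
Its fixed point defines $v_l$, and
\begin{equation}\label{crude}
\|v_l\|_{*,0}\lesssim\e^2,\qquad\|v_l\|_{*,N}\lesssim\e E_{l-1}.
\end{equation}
This proves the second bound in \eqref{ind}, and the first when $l=0$.

\subsubsection*{Bounds in $L^2$ and $L^1$}
Sum the dual of \eqref{str} over dyadic frequencies and use Lemma \ref{prod}. For $0\le j\le l$ this gives
\begin{equation}\label{L2}
\sup_t\|v_j(t)\|_{H^{N_0}}\lesssim\|Q(u,u)\|_{L^{4/3}(I_j;W^{N_0+C,3/2})}
\lesssim2^{-j/4}\|u\|_{j,N}^2\lesssim\e^22^{-j/8}.
\end{equation}
In particular $\|Q(u,u)\|_1\lesssim\|u\|_{H^{N_0}}^2\lesssim\e^2$. The kernel of $Pe^{-is\Lambda}$ has $L^1$ norm $\lesssim K^C\jp{s}^2$, as one sees from the $H^2$ norm of its symbol. So for $j<l$,
\begin{equation}\label{L1}
Pv_j=e^{it\Lambda}h_j\ \text{ on }I_l,\qquad\|h_j\|_1\lesssim\e K^C2^{3j}.
\end{equation}

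\subsubsection*{Improvement of \eqref{crude}}
Let $l\ge1$. On $I_l$ write $u=u'+u''+u'''$, where the three terms collect the $v_j$ with $j\le\theta_1l$, with $\theta_1l<j\le\theta_2l$, and with $\theta_2l<j\le l$. By \eqref{tame}, \eqref{ind} and \eqref{crude},
\[
\|\B_l(u''+u''',u''+u''')\|_{*,0}\lesssim\e^2(l+2)^{-4}+\e^2\|v_l\|_{*,0}.
\]

Every other term of $\B_l(u,u)$ has $u'$ as one of its inputs. In these terms we apply $P$ to both inputs. By \eqref{tame}, the error is $\lesssim\e^2K^{-N}T^{1/16}\le\e^2T^{-1/2}$.

If the other input is $u'$ or $u''$, Lemma \ref{reg} and \eqref{L1} bound the term by
\[
\e^2K^CT^{6\theta_2-\sigma/12}=\e^2K^CT^{-\sigma/24}.
\]

Suppose the other input is $u'''$. By \eqref{disp}, Bernstein's inequality, \eqref{L1} and \eqref{L2}, we have on $I_l$
\[
\|Pu'\|_6\lesssim\e K^CT^{3\theta_1-1},\qquad\|u'''\|_2\lesssim\e T^{-\theta_2/8}.
\]
Lemma \ref{prod} then bounds the quadratic term in $L^{3/2}$. By \eqref{disp} and \eqref{young}, its contribution is
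\[
\lesssim\e^2K^CT^{3\theta_1-\theta_2/8}=\e^2K^CT^{-\theta_2/16}.
\]

For small $\delta$ all these bounds are negative powers of $T=2^l$. We conclude that $\|v_l\|_{*,0}\lesssim\e^2(l+2)^{-4}$, which closes the induction for small $\e$.

The $L^4L^3$ bound follows from \eqref{ind}. Continuity in time and scattering in $H^{N_0}$ follow from \eqref{L2} and the same estimate on subintervals. Uniqueness follows from \eqref{S} with $N=0$ on short time intervals. \qed

\section{Weighted and $L^\infty$ estimates}\label{sec5}

We turn to Theorem \ref{th2}. Let $\sigma$ be as in Lemma \ref{sub}, and set
\[
\gamma=\sigma/80,\qquad\beta=\tfrac12+\gamma,\qquad m_1=\max(m,4n),
\]
with $n$ from Lemma \ref{prod}. The remaining parameters are chosen in this order: $\theta\ll\gamma$, then $\delta\ll\gamma\theta$, then an integer $M\ge1/\delta$, then $N$ large, and finally $\e$ small.

Assume that on $[0,t^*]$
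\begin{gather}
\int_0^{t^*}\|u\|_{W^{m_1,\infty}}\,dt\le1,\label{b1}\\
\|f(t)-f(t')\|_2\le\e\,2^{-l(1+\gamma)}|t-t'|^{1/2}\qquad(t,t'\in I_l\cap[0,t^*]).\label{b2}
\end{gather}
By \eqref{E}, $\|u\|_{H^N}\lesssim\e$. Summing \eqref{b2} gives
\begin{equation}\label{tail}
\|f(t)-f(t')\|_2\lesssim\e\jp{t'}^{-\beta}\qquad(t'\le t).
\end{equation}
We shall prove \eqref{b1} with right side $O(\e)$, and \eqref{b2} with $O(\e^2)$ in place of $\e$. The theorem then follows by continuity.

From now on $I=I_l\cap[0,t^*]$. Bounded values of $l$ are handled by the $H^N$ bound, so we take $T$ large. The same bound shows that $(1-P)u$ is $O(\e T^{-10})$ in all the Sobolev norms used below, and its contributions will be omitted.

We also omit \emph{negligible} errors, meaning those that are $O(T^{-j})$ for every $j$, relative to the appropriate power of $\e$. A function is \emph{concentrated} in a set if it is negligible in $L^1\cap L^\infty$ outside that set.

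\subsection{Localization of the profile}

\begin{lem}\label{wt}
For $S\ge1$ and $t\le t^*$,
\[
\|f(t)\|_{L^2(|x|\ge S)}\lesssim\e S^{-\beta+1/M}.
\]
\end{lem}

\begin{proof}
Let $X=\sum_{|\alpha|\le M}\|x^\alpha u\|_2$. On a unit cube the Gagliardo--Nirenberg inequality gives $\|u\|_{W^{2n,4}}^2\lesssim\|u\|_2\|u\|_{W^{4n,\infty}}$. Summing over cubes and using Lemma \ref{prod}, we get
\[
\|\jp{x}^MQ(u,u)\|_2\lesssim\|\jp{x}^{M/2}\jp{D}^{2n}u\|_4^2\lesssim X\|u\|_{W^{m_1,\infty}}.
\]
By interpolation, for $1\le j\le M$,
\begin{equation}\label{interp}
\|\jp{x}^{M-j}u\|_{H^{mj}}\lesssim X^{1-j/M}\|u\|_{H^{mM}}^{j/M}.
\end{equation}
The case $j=1$ bounds the commutators $[x^\alpha,\Lambda]u$. Hence
\[
X'\lesssim\e^{1/M}X^{1-1/M}+\|u\|_{W^{m_1,\infty}}X,
\]
and \eqref{b1} gives $X\lesssim\e\jp{t}^M$.

Commuting $x^\alpha$ with $e^{-it\Lambda}$ and using \eqref{interp} again, we find $\|\jp{x}^Mf(t)\|_2\lesssim\e\jp{t}^M$. Apply this at time $t'=\min(t,S^{1-1/M})$. If $t'<t$, use \eqref{tail} for $f(t)-f(t')$.
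\end{proof}

We use two kinds of building blocks on $I$, both with frequencies $\lesssim K$.
\begin{itemize}
\item For dyadic $1\le S<T$, a \emph{wave of scale $S$ and size $A$} is a function $e^{it\Lambda}h$, where $\|h\|_2\le A$ and $h$ is concentrated in $|x|\le K^CS$.
\item A \emph{wave of scale $T$ and size $A$} is a sum $\sum_J1_J(t)e^{it\Lambda}h_J$ over a partition of $I$ into intervals, where $\sum_J\|h_J\|_2^2\le A^2$. No localization is required.
\end{itemize}
Let $\chi_S$ be a smooth dyadic partition of unity in $x$, with $\chi_1$ supported near the unit ball, and let $\chi_{\le R}=\sum_{S\le R}\chi_S$.

\begin{lem}\label{dec}
Up to an error $O(\e T^{-10})$ in $L^\infty(I;L^2)$, $Pu$ is a sum of $O(\log T)$ waves, each of some scale $S\le T$ and of size $\lesssim\e KS^{-\beta}$. The waves of scale $S<T$ are $e^{it\Lambda}P\chi_Sf(t_l)$.
\end{lem}

\begin{proof}
Lemma \ref{wt} bounds the pieces $\chi_Sf(t_l)$ with $S<T$. It also bounds the rest of $f(t_l)$, which gives one wave of scale $T$.

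To treat $f(t)-f(t_l)$, divide $I$ into $2^j$ equal intervals. Let $t^{(j)}$ be the left endpoint of the one containing $t$. By \eqref{b2}, $f(t^{(j)})-f(t^{(j-1)})$ is a step function of $t$ with $2^j$ steps, each of norm $\lesssim\e2^{-j/2}T^{-\beta}$. It therefore gives a wave of scale $T$ and size $\lesssim\e T^{-\beta}$. Sum over $1\le j\le20l$. The remainder $f(t)-f(t^{(20l)})$ is $O(\e T^{-10})$.
\end{proof}

\subsection{Estimates for localized waves}

\begin{lem}\label{loc}
A wave $v$ of scale $S$ and size $A$ satisfies
\begin{align}
\|v\|_{L^\infty(I;L^4)}&\lesssim K^CA(S/T)^{3/4},\label{w1}\\
\|v\|_{L^2(I;L^\infty)}&\lesssim K^CA\min\big(S^{3/2}/T,\ (S/T)^{1/2}\big).\label{w2}
\end{align}
Let $w$ be a free wave or a wave of scale $T$, of size $A'$. If the frequencies of $v$ and $w$ lie in transversal balls in the sense of Lemma \ref{bil}, then
\begin{equation}\label{w3}
\|vw\|_{L^2(I\times\R^3)}\lesssim K^CAA'\,S/T .
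\end{equation}
\end{lem}

\begin{proof}
By square summing over the steps, we may assume that $v=e^{it\Lambda}h$ and that $w$ is free. For $S=T$ the claims follow from Bernstein's inequality, \eqref{cube} and \eqref{bil1}.

Let $S<T$. Then \eqref{w1} and the first bound in \eqref{w2} follow from \eqref{disp} and H\"older's inequality for $h$.

For the rest, split $h=\sum_\tau h_\tau$ smoothly into frequency cubes $\tau$ of side
\[
\rho=\max(1/S,\ S/T).
\]
Discard the cubes that miss the Fourier support of $h$, and choose a point $\xi_\tau\in\tau$ in that support. We have $\rho\ge T^{-1/2}$ and $S\le T\rho$. By Lemma \ref{tube}, $v_\tau=e^{it\Lambda}h_\tau$ is concentrated in the tube
\[
|x-tV(\xi_\tau)|\le K^CT\rho .
\]
Since $t\sim T$ on $I$, \eqref{meas} shows that at most $K^C$ of these tubes pass through any point. Hence
\[
|v|^2\lesssim K^C\sum_\tau|v_\tau|^2,
\]
and it suffices to prove the estimates for each $v_\tau$, with $\|h_\tau\|_2$ in place of $A$.

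If $S\ge\sqrt T$, then $\rho=S/T$. In this case \eqref{cube} gives the second bound in \eqref{w2}, and \eqref{bil1} gives \eqref{w3}.

If $S\le\sqrt T$, then $\rho=1/S$ and only \eqref{w3} remains. The function $h_\tau$ is concentrated in $|x|\le K^CS$, so \eqref{disp} gives $|v_\tau|\lesssim K^C(S/T)^{3/2}\|h_\tau\|_2$. By \eqref{bil2}, the $L^2$ norm of $w$ on the tube is $\lesssim K^C(T/S)^{1/2}A'$. Multiplying these two bounds gives \eqref{w3}.
\end{proof}

\subsection{Decay of the solution}
Apply Lemma \ref{loc} to the waves of Lemma \ref{dec}. In \eqref{w1} the largest contribution comes from $S=T$, because $\beta<3/4$. In \eqref{w2} it comes from $S\sim\sqrt T$. By Bernstein's inequality,
\begin{equation}\label{decay}
\|u\|_{L^\infty(I;W^{m_1,4})}\lesssim\e K^CT^{-\beta},\qquad
\|u\|_{L^2(I;W^{m_1,\infty})}\lesssim\e K^CT^{-1/2-\gamma/2}.
\end{equation}
Thus $\int_I\|u\|_{W^{m_1,\infty}}\,dt\lesssim\e T^{-\gamma/4}$. Summing over $l$ improves \eqref{b1}. We also obtain, from Lemma \ref{prod},
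\begin{equation}\label{Qb}
\|Q(u,u)\|_{L^\infty(I;L^2)}\lesssim\e^2K^CT^{-1-2\gamma}.
\end{equation}

\section{Estimates on the profile}\label{sec6}

It remains to prove that, for every interval $J\subset I$,
\begin{equation}\label{goal}
\Big\|\int_Je^{-is\Lambda}Q(Pu,Pu)\,ds\Big\|_2\lesssim\e^2T^{-1-\gamma}|J|^{1/2}.
\end{equation}

\subsection{Non-concentration in frequency}

\begin{lem}\label{L4}
For dyadic $R\ge1$,
\[
\big\|\mathcal F\big(\chi_{\le R}f(t_l)\big)\big\|_4\lesssim\e R^{1/4-2\gamma}.
\]
\end{lem}

\begin{proof}
Let $g_j=f(t_{j+1})-f(t_j)$ for $j<l$. We first claim that
\begin{equation}\label{Linf}
\|\hat g_j\|_\infty\lesssim\e2^{j(1-8\gamma)}.
\end{equation}
In proving this, $T$, $K$ and $P$ refer to the interval $I_j$. Let $S\sim T^{\sigma/4}$ be dyadic, and split
\[
Pf(s)=P\chi_{\le S}f(t_j)+r(s),\qquad s\in I_j .
\]
By Lemma \ref{wt} and \eqref{tail}, $\|r\|_2\lesssim\e KS^{-1/2}$. By the Cauchy--Schwarz inequality in $\eta$, the terms containing $r$ contribute $\lesssim\e^2K^CTS^{-1/2}$ to $\hat g_j$.

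The first summand does not depend on $s$, and its Fourier transform is $O(\e S^{3/2})$. Integrating $e^{is\phi}$ in time and using Lemma \ref{sub}, we bound its self-interaction by $\e^2K^CS^3T^{1-\sigma}$. The total is $\lesssim\e^2K^CT^{1-\sigma/8}$. This proves \eqref{Linf}, since $8\gamma=\sigma/10$.

We also have $\|g_j\|_2\lesssim\e2^{-j/2}$. Interpolating with \eqref{Linf}, or using the Hausdorff--Young and H\"older inequalities, we get
\[
\|\mathcal F(\chi_{\le R}\,g_j)\|_4\lesssim\e\min\big(2^{j(1/4-4\gamma)},\ R^{3/4}2^{-j/2}\big).
\]
Use the first bound for $2^j\le R^{1+4\gamma}$ and the second otherwise, and sum over $j$. The datum contributes $O(\e)$.
\end{proof}

\subsection{Partition of the phase space}
Fix an interaction $(a,b,c)$ and write $\zeta=\xi-\eta$. Take $C_1$ large and then $C_2$ much larger, both depending only on the system. Decompose both inputs by a smooth partition of unity into frequency balls of radius $K^{-C_2}$. There are $K^C$ pairs of balls $B_1,B_2$. For each pair, one of the following holds for all $\eta\in B_1$ and $\zeta\in B_2$.
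\begin{enumerate}
\item[(i)] $|\phi|\ge K^{-C_1}$.
\item[(ii)] $|V_b-V_c|\geq K^{-C_1}$, and $(B_1,\Lambda_b)$ is transversal to $(B_2,\Lambda_c)$.
\item[(iii)] $|\Theta|\ge K^{-C_1}$, and both $(B_1,\Lambda_b)$ and $(B_2,\Lambda_c)$ are transversal to $(B_1+B_2,\Lambda_a)$.
\end{enumerate}
To see this, look at the centers of the balls. If $|\phi|$ or $|V_b-V_c|$ is at least $2K^{-C_1}$ there, we are in case (i) or (ii). Otherwise \eqref{G} shows that $|\Theta|$, and hence $|V_a-V_c|$, is much larger than $K^{-C_1}$. The same is then true of $|V_a-V_b|$, and we are in case (iii).

We estimate the contribution of one pair to \eqref{goal}.

\subsection{The region without time resonances}
Consider case (i). If $|J|\le1$, the first bound in \eqref{decay} gives $\e^2K^CT^{-1-2\gamma}|J|$, which suffices.

If $|J|\ge1$, integrate by parts in $s$. The localized symbol $q/\phi$ obeys H\"older's inequality with constant $K^C$, by Lemma \ref{prod}. The boundary terms are
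\[
\lesssim K^C\|Pu\|_{L^\infty(I;L^4)}^2\lesssim\e^2K^CT^{-1-2\gamma}.
\]
By \eqref{decay} and \eqref{Qb}, the cubic terms are
\[
\lesssim K^C|J|^{1/2}\|Q(u,u)\|_{L^\infty(I;L^2)}\|Pu\|_{L^2(I;L^\infty)}\lesssim\e^3K^CT^{-3/2}|J|^{1/2}.
\]
Both bounds are stronger than \eqref{goal}.

\subsection{Interactions with a wave of large scale}
In cases (ii) and (iii), decompose both inputs by Lemma \ref{dec}. Let $R\sim T^{1/2+\theta}$ be dyadic. Consider waves $v_1,v_2$ of scales $S_1\le S_2$, in either order, with $S_2>R$. By Lemma \ref{prod} we may replace $T_q$ by a product of translates, at the cost of a factor $K^C$. The estimates of Lemma \ref{loc} are unaffected by translations.

In case (ii), the contribution to \eqref{goal} is at most $|J|^{1/2}\|v_1v_2\|_{L^2(I\times\R^3)}$.

In case (iii) we argue by duality. Let $w$ be a free $\Lambda_a$-wave of unit size with frequencies in $B_1+B_2$. Then
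\[
\Big|\int_J\!\int v_1v_2\bar w\,dx\,ds\Big|\le|J|^{1/2}\|v_1w\|_{L^2(I\times\R^3)}\|v_2\|_{L^\infty(I;L^2)}.
\]

In both cases \eqref{w3} gives the bound
\begin{align*}
\e^2K^C|J|^{1/2}\,T^{-1}S_1^{1-\beta}S_2^{-\beta}
&\le\e^2K^C|J|^{1/2}\,T^{-1}S_2^{-2\gamma}\\
&\lesssim\e^2K^C|J|^{1/2}\,T^{-1-\gamma-2\gamma\theta}.
\end{align*}
Since $\delta\ll\gamma\theta$, this remains acceptable after summing over all waves and all pairs of balls.

\subsection{Interactions of wave packets}
We are left with the inputs $e^{is\Lambda_b}h_1$ and $e^{is\Lambda_c}h_2$, where $h_1,h_2$ are frequency localizations of components of $\chi_{\le R}f(t_l)$. In this subsection $X\lessapprox Y$ means $X\lesssim T^{C\theta}Y$.

Split $h_1$ and $h_2$ into frequency cubes $\tau$ and $\tau'$ of side $\rho=T^{-1/2}$, and set
\[
g_{\tau\tau'}=\int_Je^{-is\Lambda_a}T_q\big(e^{is\Lambda_b}h_{1,\tau},\,e^{is\Lambda_c}h_{2,\tau'}\big)\,ds .
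\]
Choose points $\eta\in\tau\cap B_1$ and $\zeta\in\tau'\cap B_2$. By Lemma \ref{tube}, the two inputs are concentrated within distance $\lessapprox\sqrt T$ of $sV_b(\eta)$ and $sV_c(\zeta)$. So $g_{\tau\tau'}$ is negligible unless
\begin{equation}\label{par}
|V_b(\eta)-V_c(\zeta)|\lessapprox\rho .
\end{equation}
This disposes of case (ii).

In case (iii) we keep only the pairs satisfying \eqref{par}. By \eqref{meas}, each $\tau$ has $\lessapprox1$ partners $\tau'$, and conversely. Duality and \eqref{bil1} give
\begin{equation}\label{atom}
\|g_{\tau\tau'}\|_2\lessapprox|J|^{1/2}\rho\,\|h_{1,\tau}\|_2\|h_{2,\tau'}\|_2 .
\end{equation}

We claim that the $g_{\tau\tau'}$ are almost orthogonal. The Fourier transform of $g_{\tau\tau'}$ is supported within $O(\rho)$ of $\xi=\eta+\zeta$. By Lemma \ref{tube}, the function itself is concentrated within distance $\lessapprox\sqrt T$ of the segment
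\[
\{s(V_c(\zeta)-V_a(\xi)):s\in I\}.
\]
Suppose that its inner product with the term attached to $(\tilde\eta,\tilde\zeta)$ is not negligible. Write $\mathcal O$ for quantities $\lessapprox\rho$. The Fourier supports must meet, so
\begin{equation}\label{o1}
(\tilde\eta-\eta)+(\tilde\zeta-\zeta)=\mathcal O .
\end{equation}
The neighborhoods of the two segments must also meet. Since $s\sim T$ on $I$, there is a real $\lambda$ with
\[
V_c(\tilde\zeta)-V_c(\zeta)=\lambda\nabla_\xi\phi+\mathcal O .
\]
By \eqref{par}, the same formula holds for $V_b(\tilde\eta)-V_b(\eta)$.

Let $\Delta=|\tilde\eta-\eta|+|\tilde\zeta-\zeta|$. Taylor's formula gives
\begin{equation}\label{o2}
\begin{aligned}
\tilde\eta-\eta&=-\lambda H_b^{-1}\nabla_\xi\phi+O(K^C\Delta^2)+\mathcal O,\\
\tilde\zeta-\zeta&=-\lambda H_c^{-1}\nabla_\xi\phi+O(K^C\Delta^2)+\mathcal O .
\end{aligned}
\end{equation}
Add these identities and use \eqref{o1}. This yields $\lambda\Theta=O(K^C\Delta^2)+\mathcal O$. Since $|\Theta|\ge K^{-C_1}$, substituting back in \eqref{o2} gives
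\[
\Delta\le K^{C}\Delta^2+\mathcal O,
\]
where the exponent of $K$ does not depend on $C_2$. But $\Delta\le4K^{-C_2}$. For large $C_2$ we conclude that $\Delta\lessapprox\rho$. Thus each $g_{\tau\tau'}$ is orthogonal to all but $\lessapprox1$ of the others, up to negligible errors.

By H\"older's inequality, $\sum_\tau\|h_{i,\tau}\|_2^4\lesssim\rho^3\|\hat h_i\|_4^4$. Combining this with \eqref{atom} and Lemma \ref{L4}, we obtain
\begin{align*}
\Big\|\sum g_{\tau\tau'}\Big\|_2
&\lessapprox|J|^{1/2}\rho^{5/2}\|\hat h_1\|_4\|\hat h_2\|_4\\
&\lessapprox\e^2|J|^{1/2}T^{-5/4}R^{1/2-4\gamma}
\lessapprox\e^2|J|^{1/2}T^{-1-2\gamma}.
\end{align*}
Since $\theta\ll\gamma$, this proves \eqref{goal}.

Both \eqref{b1} and \eqref{b2} have now been improved, so the solution is global and obeys the stated bounds. Convergence of the profile follows from \eqref{tail}. This completes the proof of Theorem \ref{th2}. \qed

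\appendix
\section{Tools from harmonic analysis}

In this appendix $\Lambda$ is any one of the $\Lambda_a$.

\begin{lem}\label{prod}
There is an integer $n$ such that each $q_{abc}$ has a representation
\[
T_q(f,g)(x)=\iint\mathcal K(y,z)\,(\jp{D}^{2n}f)(x-y)\,(\jp{D}^{2n}g)(x-z)\,dy\,dz,
\]
with $\mathcal K$ bounded and rapidly decreasing. So $T_q$ obeys H\"older's inequality with a loss of $2n$ derivatives, or with constant $K^C$ on frequencies $\lesssim K$. The latter also holds for any symbol supported in such frequencies whose derivatives of order at most $7$ are $O(K^C)$.
\end{lem}

\begin{proof}
For large $n$, all derivatives of $q\jp{\eta}^{-2n}\jp{\xi-\eta}^{-2n}$ are integrable on $\R^6$. In the last case, the kernel has $L^1$ norm $O(K^C)$ by integration by parts.
\end{proof}

By \eqref{D}, on each ball of radius $K^{-C}$ in $|\xi|\lesssim K$ the map $V$ is a diffeomorphism with bounds $K^C$. Hence, uniformly in $v$ and $\rho$,
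\begin{equation}\label{meas}
\big|\{|\xi|\lesssim K:\ |V(\xi)-v|\le\rho\}\big|\lesssim K^C\rho^3 .
\end{equation}

\begin{lem}\label{stat}
Let $R^2\ge|t|\ge1$. Suppose that $\hat g$ is supported in $|\xi|\lesssim K$ and that $|\partial^\alpha\hat g|\le AR^{|\alpha|}$ for $|\alpha|\le4$. Then
\[
\|e^{it\Lambda}g\|_\infty\lesssim K^CA(R/|t|)^3 .
\]
Consequently, for any $h$ with frequencies $\lesssim K$,
\begin{align}
\|e^{it\Lambda}h\|_p&\lesssim K^C\jp{t}^{-3(1/2-1/p)}\|h\|_{p'}\qquad(2\le p\le\infty),\label{disp}\\
\|e^{it\Lambda}h\|_{L^4_tL^3_x}&\lesssim K^C\|h\|_2 .\label{str}
\end{align}
If moreover $\hat h$ is supported in a cube of side $\lesssim\rho\le1$, then
\begin{equation}\label{cube}
\|e^{it\Lambda}h\|_{L^2_tL^\infty_x}\lesssim K^C\rho^{1/2}\|h\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Decompose the oscillatory integral according to the size of $|V(\xi)-x/t|$. The region where it is at most $R/|t|$ is estimated by \eqref{meas}. Where it is comparable to a dyadic $r\ge R/|t|$ we have $1/r\le R$, so each integration by parts gains $K^CR/(|t|r)$. Four integrations and \eqref{meas} give a summable series.

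Taking $R=|t|^{1/2}$ gives \eqref{disp} for $p=\infty$, and the other cases follow by interpolation. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality give \eqref{str}. For a cube, the kernel is $\lesssim K^C\min(\rho^3,|t|^{-3/2})$. Its time integral is $\lesssim K^C\rho$, and $TT^*$ gives \eqref{cube}.
\end{proof}

\begin{lem}\label{tube}
Let $\chi\in C_c^\infty$, $T^{-1/2}\le\rho\le1$, $|\xi_0|\lesssim K$ and $|t|\le2T$. The kernel of $e^{it\Lambda}\chi((D-\xi_0)/\rho)$ is concentrated in $|x-tV(\xi_0)|\le K^CT\rho$.
\end{lem}

\begin{proof}
Outside this set the gradient of the phase is at least $\frac12|x-tV(\xi_0)|$. Since $T\rho^2\ge1$, each integration by parts gains at least a factor $K^{-1}=T^{-\delta}$, together with decay in $x$.
\end{proof}

\begin{lem}\label{bil}
Call $(B,\Lambda_b)$ and $(B',\Lambda_a)$ \emph{transversal} if $B,B'$ are balls of radius at most $1$ and there is a unit vector $e$ with
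\[
e\cdot(V_b(\eta)-V_a(\zeta))\ge K^{-C}\qquad(\eta\in B,\ \zeta\in B').
\]
In this case let $w=e^{it\Lambda_a}w_0$, with $\hat w_0$ supported in $B'$. If $\hat h$ is supported in $B$ and in a cube of side $\lesssim\rho$, then
\begin{equation}\label{bil1}
\|(e^{it\Lambda_b}h)\,w\|_{L^2(\R^{1+3})}\lesssim K^C\rho\,\|h\|_2\|w_0\|_2 .
\end{equation}
For $v\in V_b(B)$ and $r>0$,
\begin{equation}\label{bil2}
\|w\|_{L^2(\{|x-tv|\le r\})}\lesssim K^Cr^{1/2}\|w_0\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Take $e=e_1$. For fixed $\eta'=(\eta_2,\eta_3)$, the map
\[
(\eta_1,\zeta)\mapsto(\eta+\zeta,\ \Lambda_b(\eta)+\Lambda_a(\zeta))
\]
is injective, with Jacobian at least $K^{-C}$ in absolute value. Apply Plancherel's theorem in $(t,x)$. Then apply the Minkowski and Cauchy--Schwarz inequalities in $\eta'$, which ranges over a set of area $\lesssim\rho^2$. This gives \eqref{bil1}.

Next, $\partial_{\zeta_1}(\Lambda_a(\zeta)+v\cdot\zeta)\ge K^{-C}$ on $B'$. For fixed $x_1$, Plancherel's theorem in $(t,x_2,x_3)$ bounds the $L^2$ norm of $w(t,x+tv)$ by $K^C\|w_0\|_2$. Integrating over $|x_1|\le r$ gives \eqref{bil2}.
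\end{proof}

\end{document}
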